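\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\na}{\nabla}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{A necessary and sufficient condition for uniform log-Sobolev inequalities for mean-field quantum Gibbs samplers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lindbladian of Chen, Kastoryano and Gily\'en is a quantum counterpart of the Glauber dynamics. For non-commuting spins with all-to-all interactions, its fast convergence is known at high temperature, and for special models by means of their symmetries. We determine exactly when its log-Sobolev constant is bounded below uniformly in the number $N$ of spins, for arbitrary two-body Hamiltonians with bounded fields and couplings of order $1/N$. This happens if and only if the free energy of product states satisfies a Polyak-\L ojasiewicz inequality uniformly in $N$. No symmetry, sign or smallness condition is imposed. In this regime the sampler has a constant spectral gap and mixes in time $\mathcal O(\log N)$. For permutation-invariant models, the condition says that the mean-field equation has a unique solution, which is non-degenerate. In particular it holds in the whole paramagnetic phase of the transverse-field Curie-Weiss model. For qubits it holds as soon as the top eigenvalue of the coupling matrix stays below the temperature, and this threshold is sharp.
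\end{abstract}

\section{Introduction}

\subsection{Quantum Gibbs sampling and mean-field free energy}

Consider $N$ sites, each carrying a copy of $\mathbb C^d$. Put $q=d^2-1$ and fix a basis of the traceless Hermitian $d\times d$ matrices, orthonormal for $d^{-1}\Tr$ (the Pauli matrices if $d=2$). Placing one of them on one site gives a family $s=(s_a)_{a\in I}$ indexed by $I=\{1,\dots,N\}\times\{1,\dots,q\}$. We write $a\sim i$ when $s_a$ acts on site $i$. Up to a constant, any two-body Hamiltonian reads
\begin{equation}\label{eq:H}
H=-h\cdot s-\frac12\, s\cdot Js\,,
\end{equation}
where $h\in\R^I$ and $J$ is real symmetric, with $J_{ab}=0$ when $a,b$ belong to the same site. The inverse temperature is absorbed in $H$, so the Gibbs state is $\rho=e^{-H}/\Tr e^{-H}$.

Write $A(t)=e^{\ii tH}Ae^{-\ii tH}$ and decompose $s_a(t)=\sum_\nu e^{\ii\nu t}s_{a,\nu}$ along the Bohr frequencies. With $\hat s_a(\omega)=(2\pi)^{-1/4}\sum_\nu e^{-(\omega-\nu)^2/4}s_{a,\nu}$, the sampler of Chen, Kastoryano and Gily\'en (CKG) \cite{CKG} acts on observables by
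\[
\mathcal LX=\ii[H_{\rm coh},X]+\mathcal TX-\frac12\{\mathcal T1,X\}\,,\qquad
\mathcal TX=\sum_{a\in I}\int_\R\gamma(\omega)\,\hat s_a(\omega)^*X\hat s_a(\omega)\,\dd\omega\,,
\]
where $H_{\rm coh}=\frac\ii2\tanh(\frac14\mathrm{ad}_H)(\mathcal T1)$. We allow both usual weights, namely the Gaussian one $\gamma(\omega)=e^{-(\omega+1)^2/2}$ and the Metropolis one $\gamma(\omega)=e^{-(\omega+1/2)_+}$. The generator $\mathcal L$ is symmetric for the KMS scalar product $\Tr(X^*\rho^{1/2}Y\rho^{1/2})$. We denote by $\sigma_t$ the state at time $t$, which converges to $\rho$.

The mean-field approximation only involves product states. For $\theta\in\R^I$, let
\[\rho_\theta=e^{\theta\cdot s}/\Tr e^{\theta\cdot s}\,,\qquad \mu(\theta)=\Tr(\rho_\theta s)\,.\]
The map $\mu$ acts site by site. It is a Lipschitz diffeomorphism from $\R^I$ onto the bounded open convex set $\mathcal M$ of magnetisations of faithful product states. Denoting by $S(\sigma)$ the von Neumann entropy, the mean-field free energy at $m=\mu(\theta)$ and its gradient are
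\begin{equation}\label{eq:F}
F(m)=-h\cdot m-\frac12\,m\cdot Jm-S(\rho_\theta)\,,\qquad \na F(m)=\theta-h-Jm\,.
\end{equation}
The function $F$ extends continuously to $\overline{\mathcal M}$. As the entropy has infinite slope at the boundary, the sum of $F$ and of a Lipschitz function reaches its minimum in $\mathcal M$.

\subsection{Convergence rates}

Let $\V$ be the space of operators on $(\mathbb C^d)^{\otimes N}$ with the Hilbert-Schmidt norm. For $\psi=\rho^{1/4}X\rho^{1/4}\in\V$, the Dirichlet form is $\mathcal E(\psi)=-\Tr(X^*\rho^{1/2}(\mathcal LX)\rho^{1/2})$. With $S(\sigma|\rho)=\Tr\sigma(\ln\sigma-\ln\rho)$, the optimal constant in the log-Sobolev inequality (LSI) is
\[\alpha_N=\inf_{\sigma\neq\rho}\frac{\mathcal E(\sigma^{1/2})}{S(\sigma|\rho)}\,,\]
where $\sigma$ runs over states. At the mean-field level, the Polyak-\L ojasiewicz (P\L) constant $\lambda_N$ is the largest number such that
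\[\forall m\in\mathcal M,\qquad 2\lambda_N\,(F(m)-\min F)\leqslant|\na F(m)|^2\,.\]
It governs the convergence of the gradient flow of $F$, a classical system in dimension $qN$, whereas $\alpha_N$ concerns all states of an exponentially large space.

\subsection{Motivation and objective}

A lower bound on $\alpha_N$ independent of $N$ yields a constant spectral gap and a logarithmic mixing time. One would like to read from equilibrium thermodynamics the exact range of parameters in which it holds. For classical spins, mean-field models are the first test of such a correspondence. For quantum spins, the general results available for all-to-all interactions are perturbative, and the sharp ones treat particular models. We are not aware of a result covering the paramagnetic phase of the transverse-field Curie-Weiss model. Our objective is to prove, for all two-body mean-field Hamiltonians, that
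\begin{equation}\label{eq:goal}
\liminf_{N\to\infty}\alpha_N>0\qquad\Leftrightarrow\qquad\liminf_{N\to\infty}\lambda_N>0\,.
\end{equation}

Two features of the quantum problem stand in the way. The collective variables do not commute, so linearising the interaction does not turn $\rho$ into a mixture of product states. Moreover the jumps of the sampler involve the Hamiltonian evolution, which is non-linear at the mean-field level and may be unstable. Thus a spin is not simply updated in its instantaneous local field.

\subsection{Overview of the results and organisation}

The equivalence \eqref{eq:goal} is Theorem~\ref{thm:final}. Its main part is the non-asymptotic Theorem~\ref{thm:LSI}, which also gives the gap and the mixing time. Corollary~\ref{cor:homogeneous} makes the criterion explicit for permutation-invariant models, and Corollary~\ref{cor:spectral} gives a spectral condition for qubits.

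The central observation is that the Dirichlet form is a sum of squares of operators whose collective averages are almost normal. It therefore also controls the adjoints of these averages. This forces the local fields to be almost constant along the Hamiltonian evolution (Lemma~\ref{lem:static}). A weak measurement of finitely many collective variables then reduces the problem to an inequality for $F$, up to a defect of order one. We remove this defect by a linearisation.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:LSI} contains the proof of Theorem~\ref{thm:LSI}, and Section~\ref{sec:other} the remaining ones.

\subsection{Related works}

On lattices, the CKG sampler has a constant gap at high temperature \cite{RFA}. In dimension one it has a constant gap and a uniform LSI at all temperatures \cite{BC,CDL1}. Chen, Ding and Lu \cite{CDL2} recently reached the critical point of the transverse-field Ising model on $\mathbb Z^D$. These proofs rely on the geometry of the lattice.

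For all-to-all interactions, Bergamaschi \cite{Ber} proved a constant gap at sufficiently high temperature; see also \cite{BDP} concerning rapid mixing. The closest sharp results concern the mean-field Heisenberg ferromagnet. The order of its gap was found by Basso et al.\ \cite{BBLRS} for the Davies generator, and by Raikovich et al.\ \cite{RMCG} at criticality and for the CKG sampler. Both works use the $\mathrm{SU}(2)\times\mathfrak S_N$ symmetry. Metastability is studied in \cite{ELRS} for the interchange model, and Huang \cite{Huang} proved slow mixing for the quantum Curie-Weiss model at low temperature and weak field.

For classical diffusions, the analogue of \eqref{eq:goal} was conjectured (in a stronger form) in \cite{DGPS}. Monmarch\'e \cite{Mon} proved it for a class of models with a unique minimiser, building on \cite{BBD}. From \cite{Mon} we take the transfer of a P\L{} inequality to a Moreau envelope, in Section~\ref{sec:coarse}. Our weak measurement plays the role of the Gaussian decompositions of \cite{BB,Eldan}. Bounding the entropy by a number of excitations, and the latter by the Dirichlet form, is also the scheme of \cite{CDL1,CDL2}, where the number operator is transported along a path of Hamiltonians. The linearisation at a bounded number of excitations is in the spirit of Bogoliubov theory \cite{LNSS}.

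\section{Results for the inequality equivalence}\label{sec:results}

\subsection{Mean-field Hamiltonians and inequalities}

The following is the only condition on the model, and is in force throughout.

\begin{assumption}\label{ass}
For all $a,b\in I$, $|h_a|\leqslant\kappa$ and $|J_{ab}|\leqslant\kappa/N$. The numbers $\kappa>0$ and $d\geqslant2$ are arbitrary but do not depend on $N$.
\end{assumption}

In particular the Hilbert-Schmidt norm $\|J\|_2$, hence the operator norm $\|J\|$, is at most $q\kappa$. When we consider a sequence $(H_N)$, no relation between its terms is required. Besides the two sides of \eqref{eq:goal}, we use two inequalities:
\begin{enumerate}
\item Error bound with constant $\lambda>0$: there exists $m^*\in\mathcal M$ such that
\begin{equation}\label{eq:EB}
\forall m\in\mathcal M,\qquad|\na F(m)|\geqslant\lambda|m-m^*|\,.
\end{equation}
\item Approximate P\L{} inequality: there exists $A>0$ such that, as $N\to\infty$,
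\begin{equation}\label{eq:aPL}
\sup_{m\in\mathcal M}\left(F(m)-\min F-A|\na F(m)|^2\right)=o(N)\,.
\end{equation}
\end{enumerate}
With constants independent of $N$, for large $N$, we will establish
\[\text{P\L}\ \Rightarrow\ \eqref{eq:aPL}\ \Rightarrow\ \eqref{eq:EB}\ \Rightarrow\ \text{P\L}\,,\qquad\qquad\eqref{eq:EB}\ \Rightarrow\ \text{LSI}\ \Rightarrow\ \eqref{eq:aPL}\,.\]

\subsection{Intermediary results}

\subsubsection{The error bound implies a uniform LSI}

\begin{theorem}\label{thm:LSI}
There exist $c,C>0$, depending only on $d,\kappa,\lambda$, with the following property. For any $N\geqslant1$, if \eqref{eq:EB} holds, then $\alpha_N\geqslant c$, the spectral gap of $\mathcal L$ is at least $c$, and for all initial states and all $t\geqslant0$,
\[S(\sigma_t|\rho)\leqslant e^{-2ct}S(\sigma_0|\rho)\,,\qquad\|\sigma_t-\rho\|_1\leqslant C\sqrt N\,e^{-ct}\,.\]
\end{theorem}

\subsubsection{A uniform LSI implies the approximate P\L{} inequality}

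\begin{theorem}\label{thm:converse}
If $\liminf\alpha_N>0$, then \eqref{eq:aPL} holds.
\end{theorem}

This is proven in Section~\ref{sec:converse} by testing the LSI on product states. Their Dirichlet form involves $\na F$ along a whole Hartree trajectory, which we control by the conservation of $F$.

\subsubsection{Mean-field implications}

\begin{lemma}\label{lem:growth}
Under \eqref{eq:EB}, $m^*$ is the only critical point of $F$, and for some $C=C(d,\kappa)$,
\[\forall m\in\overline{\mathcal M},\qquad\frac\lambda4|m-m^*|^2\leqslant F(m)-F(m^*)\leqslant C|m-m^*|^2\,.\]
In particular $\lambda_N\geqslant\lambda^2/(2C)$. The upper bound holds at any critical point $m^*$, without \eqref{eq:EB}.
\end{lemma}

\begin{proposition}\label{prop:improve}
If \eqref{eq:aPL} holds, there exists $\lambda>0$ such that \eqref{eq:EB} holds for all large $N$.
\end{proposition}

Both statements are proven in Section~\ref{sec:coarse}.

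\subsection{Final general result}

The four previous statements give at once:

\begin{theorem}\label{thm:final}
For any sequence of Hamiltonians \eqref{eq:H} satisfying Assumption~\ref{ass}, the following are equivalent:
\begin{enumerate}
\item \emph{(uniform LSI)} $\liminf\alpha_N>0$;
\item \emph{(uniform P\L)} $\liminf\lambda_N>0$;
\item \emph{(uniform error bound)} for some $\lambda>0$, \eqref{eq:EB} holds for all large $N$.
\end{enumerate}
In that case, the sampler is $\varepsilon$-close to $\rho$ in trace norm after a time $\mathcal O(\ln(N/\varepsilon))$, from any initial state.
\end{theorem}

For permutation-invariant models, the criterion reduces to a function of $q$ variables. Write $s_i=(s_a)_{a\sim i}$.

\begin{corollary}\label{cor:homogeneous}
Let $H_N=-\sum_i\mathsf h\cdot s_i-\frac1N\sum_{i<j}s_i\cdot\mathsf Js_j$, with $\mathsf h\in\R^q$ and $\mathsf J$ real symmetric. Let $\mathsf F$ be defined by \eqref{eq:F} on a single site, with $(\mathsf h,\mathsf J)$ in place of $(h,J)$. Then $\liminf\alpha_N>0$ if and only if $\mathsf F$ has exactly one critical point and $\na^2\mathsf F$ is invertible there.
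\end{corollary}

\begin{example}
The transverse-field Curie-Weiss model is $H_N=-\frac\beta N\sum_{i<j}Z_iZ_j-\beta\mathsf g\sum_iX_i$, with $\beta,\mathsf g>0$. The critical points of $\mathsf F$ correspond to the solutions of $z=z\tanh(\beta E)/E$, where $E=\sqrt{\mathsf g^2+z^2}$. At $z=0$, the only eigenvalue of the Hessian which may vanish is $\beta(\mathsf g/\tanh(\beta\mathsf g)-1)$. Since $\tanh(\beta E)/E$ decreases with $E$, the LSI is uniform if and only if $\tanh(\beta\mathsf g)<\mathsf g$. This is the whole paramagnetic phase.
\end{example}

\begin{example}
For the Heisenberg ferromagnet, normalised as in \cite{RMCG}, $d=2$, $\mathsf h=0$ and $\mathsf J=\frac\beta2\mathrm{Id}$. The LSI is uniform if and only if $\beta<2$. This strengthens the constant gap obtained there for the CKG sampler in the same range.
\end{example}

\subsection{A convexity condition}

The negative entropy of a qubit is $1$-strongly convex in the Bloch vector. Hence $\na^2F\geqslant1-J$ when $d=2$, and strong convexity implies \eqref{eq:EB}. We obtain a quantum mean-field version of the spectral condition of \cite{BB}.

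\begin{corollary}\label{cor:spectral}
If $d=2$ and the largest eigenvalue of $J$ is at most $1-\delta$ with $\delta>0$, the conclusions of Theorem~\ref{thm:LSI} hold with constants depending only on $\kappa$ and $\delta$.
\end{corollary}

By the last example, the threshold $1$ cannot be improved.

\begin{remark}
The necessity in Theorem~\ref{thm:final} concerns the LSI: we do not claim that the gap closes whenever the P\L{} inequality fails. Also, Assumption~\ref{ass} excludes spin glasses, whose couplings are of order $N^{-1/2}$.
\end{remark}

\section{Proof for the uniform LSI}\label{sec:LSI}

The constants $c,C>0$ may change from line to line. They depend only on $d,\kappa,\lambda$ and on the parameters shown as subscripts.

\subsection{Preliminary estimates}\label{sec:prelim}

This subsection does not use \eqref{eq:EB}. It concerns parameters $\theta$ with $|\theta|_\infty\leqslant C$.

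We view $\V$ as the tensor product over the sites of the spaces of $d\times d$ matrices. For an operator $A$, let $A^+\psi=A\psi$ and $A^-\psi=\psi A$. For an operator $Y$ on $\V$, write $\av Y_\psi=\av{\psi,Y\psi}$. For a family $Y=(Y_a)$, write $\|Y\psi\|^2=\sum_a\|Y_a\psi\|^2$.

Let $\Omega=\rho^{1/2}$ and $\Omega_\theta=\rho_\theta^{1/2}$. The latter is a product vector. Let $p_i^\theta$ be the projection, at site $i$, on its $i$-th factor, and
\[n_i^\theta=1-p_i^\theta\,,\qquad\cN_\theta=\sum_in_i^\theta\,.\]
Thus $\cN_\theta$ counts the excitations above $\Omega_\theta$. The local fields are the operators $B=h+Js$. If $b\sim i$ then $B_b$ does not act on site $i$, and for $A$ acting on that site,
\begin{equation}\label{eq:comm}
[H,A]=-\sum_{b\sim i}[s_b,A]B_b\,.
\end{equation}

The sampler enters through the expression of its Dirichlet form, see \cite[Lemma C.2]{RFA} and \cite[Lemma X.3]{CR}. With $g(t)=1/\cosh(2\pi t)$, it reads in our variables
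\begin{align}
\mathcal E(\psi)&=\int_\R g(t)\,\mathcal Q(e^{-\ii tH}\psi e^{\ii tH})\,\dd t\,,\label{eq:dirichlet}\\
\mathcal Q(\psi)&=\sum_a\int_\R\tilde\gamma(\omega)\Big\|\sum_\nu e^{-(\omega-\nu)^2/4}\big(e^{-\nu/4}s_{a,\nu}^+-e^{\nu/4}s_{a,\nu}^-\big)\psi\Big\|^2\dd\omega\,.\nonumber
\end{align}
Here $\tilde\gamma(\omega)$ is a positive numerical multiple of $e^{-\omega^2/2}$ (Gaussian weight) or of $e^{-|\omega|/2}$ (Metropolis weight). Define $f$ by $\int f(r)e^{\ii\nu r}\dd r=e^{-\nu^2/6-\nu/4}$, so that $\int f=1$ and $|f(r)|=Ce^{-3r^2/2}$, and set
\begin{align*}
D_a(t)&=\sum_\nu e^{\ii\nu t-\nu^2/6}\big(e^{-\nu/4}s_{a,\nu}^+-e^{\nu/4}s_{a,\nu}^-\big)\\
&=\int\big(f(r)s_a^+(t+r)-\bar f(r)s_a^-(t+r)\big)\dd r\,.
\end{align*}
When the time variable is omitted, it is integrated: $\|D_a\psi\|^2=\int e^{-t^2}\|D_a(t)\psi\|^2\dd t$. Integrating the vector which appears in $\mathcal Q$ against $e^{-\omega^2/2}\dd\omega$ gives a multiple of $D_a(0)\psi$. By Cauchy-Schwarz, since $e^{-t^2}\leqslant Cg(t)$,
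\begin{equation}\label{eq:DE}
\|D\psi\|^2\leqslant C\mathcal E(\psi)\,.
\end{equation}
Moreover $D\psi=0$ if and only if $\rho^{-1/4}\psi\rho^{-1/4}$ commutes with every $s_{a,\nu}$. Hence $\ker D=\mathbb C\Omega$.

We begin with a Lieb-Robinson bound.

\begin{lemma}\label{lem:LR}
Let $A,X_j,X_{j'}$ have norm at most $1$ and act on the sites $i,j,j'$, with $j\neq j'$. Put $w_i=1$ and $w_l=1/N$ for $l\neq i$. Then
\[\|[X_j,A(t)]\|\leqslant Ce^{C|t|}w_j\,,\qquad\|[X_{j'},[X_j,A(t)]]\|\leqslant Ce^{C|t|}w_jw_{j'}\,.\]
\end{lemma}

\begin{proof}
Call $u_j(t)$ and $u_{jj'}(t)$ the suprema of the left-hand sides over $X_j,X_{j'}$. With $Z=A(t)$ and $\delta_j=[X_j,\cdot]$,
\begin{align*}
-\ii\partial_t\delta_jZ&=[H,\delta_jZ]+[\delta_jH,Z]\,,\\
-\ii\partial_t\delta_{j'}\delta_jZ&=[H,\delta_{j'}\delta_jZ]+[\delta_{j'}H,\delta_jZ]+[\delta_jH,\delta_{j'}Z]+[\delta_{j'}\delta_jH,Z]\,.
\end{align*}
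In each line the first term generates isometries. By \eqref{eq:comm}, the other terms are bounded respectively by
\[Cu_j+\frac CN\sum_lu_l\qquad\text{and}\qquad Cu_{jj'}+\frac CN\Big(u_j+u_{j'}+\sum_{l\neq j}u_{jl}+\sum_{l\neq j'}u_{j'l}\Big)\,.\]
As $1/N\leqslant w_l$ and $\sum_lw_l\leqslant2$, Gr\"onwall's lemma applies to $\max_ju_j/w_j$, and then to $\max_{j\neq j'}u_{jj'}/(w_jw_{j'})$.
\end{proof}

A superscript $\theta$ on $s_a(t)$, $D$ or $\mathcal Q$ means that $H$ is replaced by $-\theta\cdot s$. The cost of this replacement is measured by
\[W_i(\theta,\psi)=\sum_{\pm}\sum_{b\sim i}\int e^{-u^2/2}\|(B_b^\pm(u)-\theta_b)\psi\|^2\dd u\,,\qquad W=\sum_iW_i\,.\]

\begin{lemma}\label{lem:freeze}
For all $\psi\in\V$ and all sites $i$,
\begin{gather}
\sum_{a\sim i}\|(D_a-D_a^\theta)\psi\|^2\leqslant CW_i(\theta,\psi)\,,\qquad c\|n_i^\theta\psi\|^2\leqslant\sum_{a\sim i}\|D_a^\theta\psi\|^2\leqslant C\|n_i^\theta\psi\|^2\,,\label{eq:freezeD}\\
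\mathcal Q(\psi)\leqslant C\min\big(\av{\cN_\theta}_\psi+W(\theta,\psi),\ N\|\psi\|^2\big)\,.\label{eq:freezeQ}
\end{gather}
\end{lemma}

\begin{proof}
By Duhamel's formula and \eqref{eq:comm}, for $a\sim i$,
\[s_a(t)-s_a^\theta(t)=-\ii\sum_{b\sim i}\int_0^te^{\ii uH}[s_b,s_a^\theta(t-u)](B_b-\theta_b)e^{-\ii uH}\dd u\,.\]
The two middle factors commute, so for both signs
\begin{equation}\label{eq:duhamel}
\|(s_a(t)-s_a^\theta(t))^\pm\psi\|^2\leqslant C|t|\sum_{b\sim i}\int_{|u|\leqslant|t|}\|(B_b^\pm(u)-\theta_b)\psi\|^2\dd u\,.
\end{equation}
The convolution of $e^{-t^2}$ with $|f|$ is $Ce^{-3t^2/5}$, and the first bound follows. The form $\sum_{a\sim i}\|D_a^\theta\cdot\|^2$ only involves site $i$, depends continuously on $\theta_i$, and its kernel is the range of $p_i^\theta$. Compactness gives the second bound. Finally,
\[\sum_\nu e^{-(\omega-\nu)^2/4\mp\nu/4}s_{a,\nu}=Ce^{\mp\omega/4}\int e^{-r^2-\ii(\omega\mp1/2)r}s_a(r)\dd r\,,\]
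and $\tilde\gamma(\omega)e^{|\omega|/2}\leqslant C$. Plancherel's formula thus gives $\mathcal Q(\psi)\leqslant CN\|\psi\|^2$ and, with \eqref{eq:duhamel}, $\mathcal Q(\psi)\leqslant2\mathcal Q^\theta(\psi)+CW(\theta,\psi)$. The form $\mathcal Q^\theta$ is a sum of bounded non-negative one-site forms vanishing on the ranges of the $p_i^\theta$, so it is at most $C\av{\cN_\theta}_\psi$.
\end{proof}

The next lemma controls fluctuations around a product state.

\begin{lemma}\label{lem:product}
Let $\bar s=s-\mu(\theta)$, and let $G$ be a real matrix with columns indexed by $I$.
\begin{enumerate}
\item $\|G\bar s^\pm\psi\|^2\leqslant C\|G\|^2\av{\cN_\theta}_\psi+C\|G\|_2^2\|\psi\|^2$.
\item If $G$ is symmetric with zero on-site blocks, $|\av{(\bar s\cdot G\bar s)^\pm}_\psi|\leqslant C\av{\cN_\theta}_\psi^{1/2}\|G\bar s^\pm\psi\|$.
\item Let $Q$ be a Hermitian sum of terms acting on at most two sites, with $|\av{Q^+}_\psi|\leqslant\av{\cN_\theta+K}_\psi$ for all $\psi$. Then $\Tr\sigma Q\leqslant4S(\sigma|\rho_\theta)+2K+4$ for all states $\sigma$.
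\end{enumerate}
\end{lemma}

\begin{proof}
We drop $\theta$ from the projections. For $a\sim i$ we have $p_i\bar s_a^\pm p_i=0$, so $\bar s_a^\pm=\bar s_a^\pm n_i+Z_a^*$ with $Z_a=p_i\bar s_a^\pm n_i$. The families $(\bar s_a^\pm n_i\psi)_a$ and $(Z_a\psi)_a$ have squared norm at most $C\av{\cN_\theta}_\psi$. For a row $v$ of $G$, $\|[v\cdot Z,v\cdot Z^*]\|\leqslant C|v|^2$, whence $\|GZ^*\psi\|^2\leqslant\|GZ\psi\|^2+C\|G\|_2^2\|\psi\|^2$. This proves item 1. In item 2, $(G\bar s^\pm)_a$ commutes with the operators at site $i$, so the same decomposition bounds the $a$-th term by $C\|n_i\psi\|\,\|(G\bar s^\pm)_a\psi\|$.

In item 3, $Q^+$ changes $\cN_\theta$ by at most $2$, so $\|(Q^+)^k\Omega_\theta\|\leqslant\prod_{j=1}^k(2j+K)$. Summing the exponential series gives $\Tr\rho_\theta e^{Q/4}\leqslant2^{K/2+1}$. By the Gibbs variational principle and the Golden-Thompson inequality, $\Tr\sigma Q/4\leqslant S(\sigma|\rho_\theta)+\ln\Tr\rho_\theta e^{Q/4}$.
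\end{proof}

For a faithful state $\tau$, put $\Ent_\tau(\psi)=\|\psi\|^2S(\psi\psi^*/\|\psi\|^2\,|\,\tau)$. The following are versions of the LSI for product states \cite{TPK} and of the Rothaus inequality \cite{OZ}. We need them for non-Hermitian $\psi$, so we include a proof.

\begin{lemma}\label{lem:ent}
For $\psi\in\V$ and $\psi^\perp=\psi-\av{\Omega,\psi}\Omega$,
\[\Ent_{\rho_\theta}(\psi)\leqslant C\av{\cN_\theta}_\psi\,,\qquad\Ent_\rho(\psi)\leqslant\Ent_\rho(\psi^\perp)+2\|\psi^\perp\|^2\,.\]
\end{lemma}

\begin{proof}
For $p\geqslant2$, Schatten norms satisfy $\|x+y\|_p^2+\|x-y\|_p^2\leqslant2\|x\|_p^2+2(p-1)\|y\|_p^2$ \cite{BCL}. Hence $t\mapsto\|x+ty\|_p^2-(p-1)t^2\|y\|_p^2$ is concave, and as in \cite{RX},
\begin{equation}\label{eq:BCL}
\Tr(|x|^{p-2}x^*y)=0\quad\Rightarrow\quad\|x+y\|_p^2\leqslant\|x\|_p^2+(p-1)\|y\|_p^2\,.
\end{equation}
Also, the derivative of $p\mapsto\|\tau^{1/p-1/2}\psi\|_p^2$ at $p=2$ is $\frac12\Ent_\tau(\psi)$. The second claim follows by differentiating \eqref{eq:BCL} at $p=2$, with $x=\av{\Omega,\psi}\rho^{1/p}$ and $y=\rho^{1/p-1/2}\psi^\perp$.

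For the first one, isolate the last site: $\rho_\theta=\rho'\otimes\tau$ and $\psi=\sum_{l=0}^q\psi_l\otimes e_l$, where $(e_l)$ is orthonormal and $e_0=\tau^{1/2}$. Apply \eqref{eq:BCL} with $p=4$, $x=\rho'^{-1/4}\psi_0\otimes\tau^{1/4}$ and $x+y=\rho_\theta^{-1/4}\psi$. For some constant $R\geqslant1$,
\[\|\rho_\theta^{-1/4}\psi\|_4^2\leqslant\|\rho'^{-1/4}\psi_0\|_4^2+R^2\sum_{l\geqslant1}\|\rho'^{-1/4}\psi_l\|_4^2\,.\]
By induction, $\|\rho_\theta^{-1/4}\psi\|_4\leqslant\|R^{\cN_\theta}\psi\|$. Stein's interpolation theorem gives $\|\rho_\theta^{1/p-1/2}\psi\|_p\leqslant\|R^{(2-4/p)\cN_\theta}\psi\|$ for $p\in[2,4]$, and we differentiate at $p=2$.
\end{proof}

\subsection{Measuring the collective variables}

In the rest of Section~\ref{sec:LSI} we assume \eqref{eq:EB}. Put $\theta^*=h+Jm^*$, so that $m^*=\mu(\theta^*)$ and $|\theta^*|_\infty\leqslant C$. We write $\rho_*,\Omega_*,p_i,n_i,\cN$ and $\bar s=s-m^*$ for the objects associated with $\theta^*$. Notice that $B-\theta^*=J\bar s$.

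Given $\varepsilon>0$, let $\xi_1,\dots,\xi_L$ be the eigenvalues of $J$ with modulus larger than $\varepsilon$, and $v_1,\dots,v_L$ corresponding orthonormal eigenvectors. By Assumption~\ref{ass} and $v_k=Jv_k/\xi_k$,
\begin{equation}\label{eq:split}
J=\sum_{k=1}^L\xi_kv_kv_k^T+J'\,,\qquad\|J'\|\leqslant\varepsilon\,,\qquad L\leqslant C\varepsilon^{-2}\,,\qquad|v_k|_\infty\leqslant\frac C{\varepsilon\sqrt N}\,.
\end{equation}
We measure the observables $M_k=v_k\cdot\bar s$ one after the other, with a Gaussian precision of order one. With $\chi(x)=(2\pi)^{-1/4}e^{-x^2/4}$, let
\[A_y=\chi(M_L-y_L)\cdots\chi(M_1-y_1)\,,\qquad y\in\R^L\,.\]
Then $U\psi=(A_y\psi)_y$ defines an isometry from $\V$ to $L^2(\R^L,\V)$. For a state $\sigma$, the outcome has density $\pi(y)=\Tr A_y\sigma A_y^*$. We denote by $\mathbb E$ the corresponding expectation, and put $\sigma_y=A_y\sigma A_y^*/\pi(y)$. Finally, let
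\[\mathcal F(\sigma)=\Tr\sigma H-S(\sigma)-F(m^*)=S(\sigma|\rho_*)-\frac12\Tr(\sigma\,\bar s\cdot J\bar s)\,.\]

\begin{lemma}\label{lem:measure}
For any unit $\psi\in\V$, family $Y$ of operators on $\V$, state $\sigma$ and $\eta>0$,
\begin{gather}
\|YU\psi-UY\psi\|^2\leqslant C_\varepsilon\sum_{a,k}\|[Y_a,M_k^+]\|^2\,,\qquad\|(M_k^+-y_k)U\psi\|\leqslant C_\varepsilon\,,\label{eq:disturb}\\
\mathbb E\mathcal F(\sigma_y)\leqslant\mathcal F(\sigma)+\eta\,\mathbb E|y|^2+C_{\varepsilon,\eta}\,.\label{eq:cost}
\end{gather}
\end{lemma}

\begin{proof}
After a Fourier transform in $y_k$, the $k$-th measurement is $\psi\mapsto(\hat\chi(z)e^{-\ii zM_k}\psi)_z$. Its commutator with $Y_a$ has norm at most $C\|[Y_a,M_k^+]\|$, which gives the first bound. For the second one, move $M_k^+-y_k$ through the later measurements, using $\|[M_k,M_l]\|\leqslant C$, and recall that $\int x^2\chi^2=1$.

Averaged over its outcome, the $k$-th measurement maps $H$ to $\int|\hat\chi(z)|^2e^{\ii zM_k}He^{-\ii zM_k}\dd z$. As $|\hat\chi|^2$ is even, this differs from $H$ by at most $C\|[M_k,[M_k,H]]\|\leqslant CN|v_k|_\infty^2\leqslant C_\varepsilon$. These maps are contractions, so $|\mathbb E\Tr\sigma_yH-\Tr\sigma H|\leqslant C_\varepsilon$. Next, the monotonicity of the relative entropy, applied to the pair $(\sigma,1)$, and the bound $A_yA_y^*\leqslant1$ give
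\[-S(\sigma)\geqslant\int S(A_y\sigma A_y^*\,|\,A_yA_y^*)\,\dd y\geqslant\int\pi\ln\pi-\mathbb ES(\sigma_y)\,.\]
We conclude with $-\int\pi\ln\pi\leqslant\eta\,\mathbb E|y|^2+\ln\int e^{-\eta|y|^2}\dd y$.
\end{proof}

A first consequence is a bound on the fluctuations which is uniform in time.

\begin{proposition}\label{prop:apriori}
For all unit $\psi\in\V$, $v\in\R^I$ and $t\in\R$,
\[S(\psi\psi^*|\rho)\leqslant C\av{\cN+1}_\psi\,,\qquad\|v\cdot\bar s^\pm(t)\psi\|^2\leqslant C|v|^2\av{\cN+1}_\psi\,.\]
\end{proposition}

\begin{proof}
Let $\sigma$ be a state, $\bar m=\Tr\sigma\bar s$ and $|v|=1$. Items 1 and 3 of Lemma~\ref{lem:product} give
\begin{equation}\label{eq:subg}
\Tr\sigma(v\cdot\bar s)^2\leqslant C(S(\sigma|\rho_*)+1)\,,
\end{equation}
and so $|\bar m|^2$ obeys the same bound. The on-site blocks of $J'$ have entries at most $C_\varepsilon/N$, so they contribute to $\bar s\cdot J'\bar s$ an operator of norm at most $C_\varepsilon$. The rest of $J'$ has operator norm at most $2\varepsilon$ and Hilbert-Schmidt norm at most $C$. By Lemma~\ref{lem:product}, the form of $(\bar s\cdot J'\bar s)^+$ is bounded by $C\varepsilon\cN+C_\varepsilon$, and
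\[\Tr(\sigma\,\bar s\cdot J'\bar s)-\bar m\cdot J'\bar m\leqslant C\varepsilon S(\sigma|\rho_*)+C_\varepsilon\,.\]
By subadditivity of the entropy and Lemma~\ref{lem:growth},
\[S(\sigma|\rho_*)-\frac12\bar m\cdot J\bar m\geqslant F(m^*+\bar m)-F(m^*)\geqslant\frac\lambda4|\bar m|^2\,.\]
The left-hand side is therefore at least $c_1S(\sigma|\rho_*)$, with $c_1=\lambda/(\lambda+2q\kappa)$. Fixing $\varepsilon$ small enough, we obtain for all states
\[\mathcal F(\sigma)\geqslant\frac{c_1}2S(\sigma|\rho_*)-C\sum_k\mathrm{Var}_\sigma(M_k)-C\,.\]
We apply this to $\sigma_y$, and write $\bar S=\mathbb ES(\sigma_y|\rho_*)$. By \eqref{eq:disturb} with $\psi=\sigma^{1/2}$,
\[\mathbb E\mathrm{Var}_{\sigma_y}(M_k)\leqslant\mathbb E\Tr\sigma_y(M_k-y_k)^2\leqslant C\,.\]
With \eqref{eq:subg}, this also gives $\mathbb E|y|^2\leqslant C(\bar S+1)$. Taking $\eta$ small in \eqref{eq:cost} yields $\mathcal F(\sigma)\geqslant c\bar S-C$.

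In particular $-C\leqslant\mathcal F(\rho)\leqslant\mathcal F(\rho_*)=0$. As $S(\sigma|\rho)=\mathcal F(\sigma)-\mathcal F(\rho)$, the first claim follows from Lemma~\ref{lem:ent} and items 1 and 2 of Lemma~\ref{lem:product}. Moreover $\|[v\cdot\bar s,M_k]\|\leqslant C$, so \eqref{eq:disturb} and \eqref{eq:subg} give
\[\Tr\sigma(v\cdot\bar s)^2\leqslant2\,\mathbb E\Tr\sigma_y(v\cdot\bar s)^2+C\leqslant C(\bar S+1)\leqslant C(S(\sigma|\rho)+1)\,.\]
The right-hand side is invariant under the Hamiltonian evolution. Apply this to the evolutions of $\psi\psi^*$ and of $\psi^*\psi$. Since $\av\cN_{\psi^*}=\av\cN_\psi$, the second claim follows from the first.
\end{proof}

\subsection{Counting the excitations}

We now show that the Dirichlet form controls the motion of the local fields, measured by
\[\widetilde W(\psi)=\sum_\pm\int e^{-u^2/2}\|(B^\pm(u)-B^+)\psi\|^2\dd u\,.\]

\begin{lemma}\label{lem:static}
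For all $\eta>0$ and unit $\psi\in\V$, $\widetilde W(\psi)\leqslant\eta\av\cN_\psi+C_\eta(\|D\psi\|^2+1)$.
\end{lemma}

\begin{proof}
Put $x^\pm(t)=(B^\pm(t)-\theta^*)\psi\in\V^I$ and $\mathsf n=\av{\cN+1}_\psi^{1/2}$. Proposition~\ref{prop:apriori}, summed over the rows of $J$, gives $\|x^\pm(t)\|\leqslant C\mathsf n$. For $a\sim i$,
\[\ii[H,s_a]=-\ii\sum_{b\sim i}[s_b,s_a](B_b-\theta_b^*)-\ii[\theta^*\cdot s,s_a]\,.\]
The last term is a Hermitian one-site operator, centred under $\rho_*$. It thus equals $(G\bar s)_a$ for a real block-diagonal $G$ with $\|G\|\leqslant C$. Using the proposition again for the rows of $JG$,
\begin{equation}\label{eq:lip}
\forall t\in\R,\qquad\|x^\pm(t)\|+\|\partial_tx^\pm(t)\|\leqslant C\mathsf n\,.
\end{equation}

Let $Z_a(t)=\sum_bJ_{ab}D_b(t)$, $z(t)=(Z_a(t)\psi)_a$ and $z'(t)=(Z_a(t)^*\psi)_a$. Writing $f\star x(t)=\int f(r)x(t+r)\dd r$ and using $\int f=1$, we have $z=f\star x^+-\bar f\star x^-$ and $z'=\bar f\star x^+-f\star x^-$. Therefore
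\begin{equation}\label{eq:conv}
z+z'=(f+\bar f)\star(x^+-x^-)\,,\qquad z-z'=(f-\bar f)\star(x^++x^-)\,.
\end{equation}
By Lemma~\ref{lem:LR}, $\|[B_a(r),B_a(r')]\|\leqslant Ce^{C|r-r'|}/N$. Left and right multiplications commute, so $\|[Z_a(t),Z_a(t)^*]\|\leqslant C/N$. Summing over $a$ gives $\|z'(t)\|^2\leqslant\|z(t)\|^2+C$, and then
\begin{equation}\label{eq:zz}
\int e^{-t^2}\big(\|z(t)\|^2+\|z'(t)\|^2\big)\dd t\leqslant C(\|D\psi\|^2+1)\,.
\end{equation}

It remains to invert the convolutions, as in Wiener's Tauberian theorem. The Fourier transforms of $f+\bar f$ and $f-\bar f$ are $2e^{-\nu^2/6}\cosh(\nu/4)$ and $-2e^{-\nu^2/6}\sinh(\nu/4)$. The first has no real zero, and the second only has a simple zero at $0$. Fix $\delta,T>0$. Take a Schwartz function $\varphi$ with compactly supported Fourier transform, such that $\int\varphi=1$ and $\int|u\varphi(u)|\dd u\leqslant\delta$. Let $\varphi_t=\varphi(\cdot-t)$. Dividing Fourier transforms, we can write
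\[\varphi_t=\varphi_t^1*(f+\bar f)\,,\qquad\varphi_t-\varphi_0=\varphi_t^2*(f-\bar f)\,,\]
where $\varphi_t^1,\varphi_t^2$ are bounded in the Schwartz space for $|t|\leqslant T$. By \eqref{eq:conv},
\[\int\varphi_t(x^+-x^-)=\int\varphi_t^1(z+z')\,,\qquad\int(\varphi_t-\varphi_0)(x^++x^-)=\int\varphi_t^2(z-z')\,.\]
By \eqref{eq:lip}, $z$ and $z'$ are bounded by $C\mathsf n$. So, in the right-hand sides, the part outside a large interval (depending on $\delta,T$) is at most $\delta\mathsf n$. The part inside is controlled by \eqref{eq:zz}. By \eqref{eq:lip} again, $\|x^\pm(t)-\int\varphi_tx^\pm\|\leqslant C\delta\mathsf n$. Altogether,
\[\sup_{|t|\leqslant T}\|x^\pm(t)-x^+(0)\|\leqslant C\delta\mathsf n+C_{\delta,T}(\|D\psi\|+1)\,.\]
The times $|u|>T$ contribute at most $Ce^{-T^2/2}\mathsf n^2$ to $\widetilde W(\psi)$. Take $T$ large and $\delta$ small.
\end{proof}

\begin{proposition}\label{prop:number}
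For all $\psi\in\V$, $\av\cN_\psi\leqslant C(\|D\psi\|^2+\|\psi\|^2)$.
\end{proposition}

\begin{proof}
We first claim that for all $\phi\in\V$ and all $\theta\in\R^I$,
\begin{equation}\label{eq:closed}
\av\cN_\phi\leqslant C\big(\|D\phi\|^2+\widetilde W(\phi)+\|(B^+-\theta)\phi\|^2\big)\,.
\end{equation}
Assume $\|\phi\|=1$ and put $m=\av{s^+}_\phi$. The right-hand side is minimal at $\theta=\av{B^+}_\phi=h+Jm$. We take this value, for which $|\theta|_\infty\leqslant C$, and call $R$ the sum in parentheses. Then $W(\theta,\phi)\leqslant CR$, and \eqref{eq:freezeD} gives $\av{\cN_\theta}_\phi\leqslant CR$. Since $|m_a-\mu(\theta)_a|\leqslant C\|n_i^\theta\phi\|$ for $a\sim i$, we get $|m-\mu(\theta)|^2\leqslant CR$. Now
\[\na F(\mu(\theta))=J(m-\mu(\theta))\,,\]
so \eqref{eq:EB} yields $|\mu(\theta)-m^*|^2\leqslant CR$. Hence $|\theta-\theta^*|^2=|J(m-m^*)|^2\leqslant CR$. The claim follows from $\|n_i\phi\|\leqslant\|n_i^\theta\phi\|+C|\theta_i-\theta_i^*|$.

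For a unit $\psi$, apply \eqref{eq:closed} to $\phi=A_y\psi$ and $\theta=\theta^*+\sum_k\xi_ky_kv_k$, and integrate over $y$. We have $B-\theta=\sum_k\xi_kv_k(M_k-y_k)+J'\bar s$. So, by \eqref{eq:disturb} and Lemma~\ref{lem:product}, the last term contributes at most $C\varepsilon^2\av\cN_{U\psi}+C_\varepsilon$.

Consider the families $(n_i)_i$, $(D_a(t))_a$ and $(B_a^\pm(t)-B_a^+)_a$. By Lemma~\ref{lem:LR} and \eqref{eq:split}, the commutator of any of their members with $M_k^+$ has norm at most $C_\varepsilon e^{C|t|}/\sqrt N$. Hence \eqref{eq:disturb} gives
\[\av\cN_{U\psi}\leqslant C\big(\|D\psi\|^2+\widetilde W(\psi)\big)+C\varepsilon^2\av\cN_{U\psi}+C_\varepsilon\,,\qquad\av\cN_\psi\leqslant2\av\cN_{U\psi}+C_\varepsilon\,.\]
Fixing $\varepsilon$ small, we get $\av\cN_\psi\leqslant C(\|D\psi\|^2+\widetilde W(\psi)+1)$. Lemma~\ref{lem:static} with $\eta$ small concludes.
\end{proof}

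\subsection{The spectral gap}

Propositions~\ref{prop:apriori} and~\ref{prop:number} give a defective LSI. To tighten it, we need the following.

\begin{proposition}\label{prop:gap}
For all $\psi\perp\Omega$, $\|D\psi\|\geqslant c\|\psi\|$.
\end{proposition}

For each fixed $N$ this follows from $\ker D=\mathbb C\Omega$, since Assumption~\ref{ass} defines a compact set of Hamiltonians. So we may assume that $N$ is large.

At site $i$, choose an orthonormal basis $(e_{i,l})_{0\leqslant l\leqslant q}$ with $e_{i,0}$ the $i$-th factor of $\Omega_*$, and let $c_{i,l}=|e_{i,0}\rangle\langle e_{i,l}|$. Those with $l\geqslant1$ are denoted by $(c_b)_{b\in I}$, so that $\cN=\sum_bc_b^*c_b$. Let $\Pi_k$ be the projection on $\{\cN=k\}$. Consider the operators
\[Y=c_{i,l}D_a(t)\,,\qquad a\sim i,\quad0\leqslant l\leqslant q,\quad t\in\R\,.\]
For such an operator we write $Y\sim i$. The symbol $\sum_Y$ stands for the sum over $(a,l)$ and the integral against $e^{-t^2}\dd t$, so that $\|D\phi\|^2=\sum_Y\|Y\phi\|^2$. In bounds on a single $Y$ we omit a factor $e^{C|t|}$, which is harmless in $\sum_Y$.

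Let $Y\sim i$. Then $Y=p_iY$. Moreover $Y$ satisfies the bounds of Lemma~\ref{lem:LR} for commutators with one-site operators on $\V$, since these are spanned by products $X^+X'^-$. Define
\begin{gather*}
\zeta_Y=\av{\Omega_*,Y\Omega_*}\,,\qquad\Gamma_{Yb}=\av{\Omega_*,Yc_b^*\Omega_*}\,,\qquad\Gamma'_{Yb}=\av{\Omega_*,c_bY\Omega_*}\,,\\
\Lambda_Y=\zeta_Y+\sum_b\big(\Gamma_{Yb}c_b+\Gamma'_{Yb}c_b^*\big)\,.
\end{gather*}
As $c_b\Omega_*=0$, the entries of $\Gamma$ and $\Gamma'$ are expectations of commutators. Thus they are at most $C/N$ if $b\not\sim i$. If $b\sim i$, then $|\Gamma_{Yb}|\leqslant C$ and $\Gamma'_{Yb}=0$. In particular $\|\Gamma\|+\|\Gamma'\|_2\leqslant C$.

Proposition~\ref{prop:apriori} gives $W_i(\theta^*,\phi)\leqslant C\av{\cN+1}_\phi/N$. Use this in \eqref{eq:freezeD} for $\phi=\Omega_*$ and for $\phi=\sum_{b\sim i}v_bc_b^*\Omega_*$. Since $D_a^{\theta^*}$ only acts on site $i$, we obtain for large $N$
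\begin{equation}\label{eq:onsite}
\sum_{Y\sim i}|\zeta_Y|^2\leqslant\frac CN\,,\qquad\sum_{Y\sim i}\Big|\sum_{b\sim i}\Gamma_{Yb}v_b\Big|^2\geqslant c\sum_{b\sim i}|v_b|^2\,.
\end{equation}

\begin{lemma}\label{lem:linear}
For $k\geqslant0$, $N^{2/3}\geqslant k+1$ and $\phi\in\V$,
\[\sum_Y\|\Pi_k(Y-\Lambda_Y)\phi\|^2\leqslant C_kN^{-1/3}\av{\cN+1}_\phi\,.\]
\end{lemma}

\begin{proof}
Let $E_jZ=\sum_{l=0}^qc_{j,l}^*Zc_{j,l}$ be the partial expectation in the vector $e_{j,0}$, and $\Delta_j=1-E_j$. The $E_j$ are commuting contractions, $p_j(\Delta_jZ)p_j=0$, and $\Delta_jZ=\sum_lc_{j,l}^*[c_{j,l},Z]$. Hence, for $Y\sim i$ and $j\neq j'$,
\begin{equation}\label{eq:Delta}
\|\Delta_jY\|\leqslant Cw_j\,,\qquad\|\Delta_j\Delta_{j'}Y\|\leqslant Cw_jw_{j'}\,.
\end{equation}
We use the Hoeffding decomposition over the sites other than $i$, truncated as
\[1=\prod_lE_l+\sum_j\Delta_j\prod_{l\neq j}E_l+\sum_{j<j'}\Delta_j\Delta_{j'}\prod_{l>j,\,l\neq j'}E_l\,.\]
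It gives $Y=Y_0+\sum_jY_j+\sum_{j<j'}Y_{jj'}$. Let $\phi'=\Pi_k\phi'$ be a unit vector. Since $p_jY_{jj'}p_j=p_{j'}Y_{jj'}p_{j'}=0$,
\[|\av{\phi',Y_{jj'}\phi}|\leqslant\frac C{N^2}\big(\|n_jn_{j'}\phi'\|\|\phi\|+\|n_j\phi'\|\|n_{j'}\phi\|+\|n_{j'}\phi'\|\|n_j\phi\|+\|n_jn_{j'}\phi\|\big)\,.\]
By Cauchy-Schwarz, the sum over $j<j'$ is at most $C_k\|(\cN+1)\phi\|/N$.

Next, $Y_0=\zeta_Yp_i+\sum_{b\sim i}\Gamma_{Yb}c_b$. Hence $Y_0+\sum_jY_j-\Lambda_Y=-\zeta_Yn_i+\sum_j\tilde Y_j$, where
\[\tilde Y_j=Y_j-\sum_{b\sim j}(\Gamma_{Yb}c_b+\Gamma'_{Yb}c_b^*)\,.\]
This operator acts on the sites $i,j$ and has norm at most $C/N$. It satisfies $p_j\tilde Y_jp_j=0$ and, by the definition of $\Gamma$ and $\Gamma'$, $\tilde Y_jp_i=n_j\tilde Y_jp_in_j$. Thus
\[|\av{\phi',\tilde Y_j\phi}|\leqslant\frac CN\big(\|n_j\phi'\|\|n_j\phi\|+\|n_j\phi'\|\|n_i\phi\|+\|n_jn_i\phi\|\big)\,.\]
Collecting the terms,
\[\|\Pi_k(Y-\Lambda_Y)\phi\|\leqslant\frac{C_k}N\|(\cN+1)\phi\|+\Big(\frac{C_k}{\sqrt N}+|\zeta_Y|\Big)\|(\cN+1)^{1/2}n_i\phi\|\,.\]
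By \eqref{eq:onsite}, the sum of the squares is at most $C_k\|(\cN+1)\phi\|^2/N$. This proves the lemma for the component of $\phi$ in $\{\cN\leqslant N^{2/3}\}$.

Now let $\phi$ lie in $\{\cN>N^{2/3}\}$, so that $\Pi_k\Lambda_Y\phi=0$. From $\|n_jY^*\phi'\|\leqslant C\|n_j\phi'\|+Cw_j$ we get $\|\cN^{1/2}Y^*\phi'\|\leqslant C_k$. Hence
\[\|\Pi_kY\phi\|\leqslant C_k\|\cN^{-1/2}\phi\|\leqslant C_kN^{-2/3}\|\cN^{1/2}\phi\|\,,\]
and we sum the squares over $Y$.
\end{proof}

\begin{lemma}\label{lem:coercive}
For large $N$ and all $v\in\mathbb C^I$, $\|\Gamma v\|\geqslant c|v|$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We prove the same bound for the real-linear map $Rv=\Gamma v+\Gamma'\bar v$. Write $v_j=(v_b)_{b\sim j}$, and suppose first that $\delta:=\max_j|v_j|\leqslant1/2$. Let $\phi$ be the normalised product of the vectors $e_{j,0}+\sum_{l\geqslant1}v_{j,l}e_{j,l}$. Let $\tilde n_j$ and $\tilde E_j$ be the analogues of $n_j$ and $E_j$ for this product. Then $\av\cN_\phi\geqslant|v|^2/2$.

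For $Y\sim i$, we have $\|\tilde n_jY\phi\|=\|[\tilde n_j,Y]\phi\|\leqslant C/N$ if $j\neq i$, while $\|\tilde n_iY\phi\|=\|\tilde n_ip_iY\phi\|\leqslant\frac12\|Y\phi\|$. As $1-|\phi\rangle\langle\phi|\leqslant\sum_j\tilde n_j$, it follows that
\[\|Y\phi\|^2\leqslant2|\av Y_\phi|^2+C/N\,.\]
The map $d_j=\tilde E_j-E_j$ has norm at most $C\delta$ and satisfies $d_j=d_j\Delta_j$. Over all sites,
\[\prod_l\tilde E_l=\prod_lE_l+\sum_jd_j\prod_{l\neq j}E_l+\sum_{j<j'}d_jd_{j'}\prod_{l<j}\tilde E_l\prod_{l>j,\,l\neq j'}E_l\,.\]
Apply this to $Y$. By \eqref{eq:Delta}, the $j$-th middle term is $\sum_{b\sim j}(\Gamma_{Yb}v_b+\Gamma'_{Yb}\bar v_b)+\mathcal O(w_j\delta^2)$, and the last sum is $\mathcal O(\delta^2)$. So $\av Y_\phi=\zeta_Y+(Rv)_Y+\mathcal O(\delta^2)$, and Proposition~\ref{prop:number} gives
\begin{equation}\label{eq:R}
c|v|^2\leqslant\|Rv\|^2+C+CN\delta^4\,.
\end{equation}

Now let $|v|=1$. Split $v=v'+v''$, where $v''$ is the restriction of $v$ to the sites at which $|v_j|>N^{-3/8}$. There are at most $N^{3/4}$ such sites. Applying \eqref{eq:R} to $N^{1/8}v'$ gives
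\[c|v'|\leqslant\|Rv'\|+CN^{-1/8}\leqslant\|Rv\|+C|v''|+CN^{-1/8}\,.\]
On the other hand, the off-site entries contribute at most $C/\sqrt N$ to each $(Rv)_Y$. Keeping only the rows $Y$ attached to the sites of $v''$ and using \eqref{eq:onsite}, we get $c|v''|\leqslant\|Rv\|+CN^{-1/8}$. Hence $\|Rv\|\geqslant c$ for large $N$.

\emph{Step 2.} We use $D\Omega=0$ to express $\Gamma'$ through $\Gamma$. Put
\[z_0=\av{\Omega_*,\Omega}\,,\qquad z_b=\av{\Omega_*,c_b\Omega}\,,\qquad z_{bb'}=\av{\Omega_*,c_bc_{b'}\Omega}\,.\]
Then $z_{bb'}$ is symmetric, $\sum|z_b|^2\leqslant1$ and $\sum|z_{bb'}|^2\leqslant2$. Jensen's inequality in the eigenbases of $\rho_*$ and $\rho$, followed by Proposition~\ref{prop:apriori}, gives $z_0\geqslant e^{-S(\rho_*|\rho)/2}\geqslant c$. By Proposition~\ref{prop:number}, $\av\cN_\Omega\leqslant C$. So Lemma~\ref{lem:linear} with $\phi=\Omega$ and $k=0,1$ shows that the arrays
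\[\zeta_Yz_0+\sum_b\Gamma_{Yb}z_b\qquad\text{and}\qquad\zeta_Yz_{b'}+\sum_b\Gamma_{Yb}z_{bb'}+\Gamma'_{Yb'}z_0\]
have $\ell^2$ norm at most $CN^{-1/6}$. Eliminating $\zeta$, we find $\|\Gamma'+\Gamma T\|\leqslant CN^{-1/6}$, where
\[T_{bb'}=z_{bb'}/z_0-z_bz_{b'}/z_0^2\,,\qquad\|T\|\leqslant C\,.\]
By Step 1, for large $N$, $\|\Gamma(v-T\bar v)\|\geqslant c|v|$ for all $v$. The real-linear map $v\mapsto v-T\bar v$ is thus injective, hence onto. Its norm is at most $C$, which concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $\phi\perp\Omega_*$ be a unit vector with $\|D\phi\|\leqslant1$, and $\phi_k=\Pi_k\phi$ (with $\phi_{-1}=0$). By Proposition~\ref{prop:number}, $\av\cN_\phi\leqslant C_0$ for some constant $C_0$. We have
\[\Pi_k\Lambda_Y\phi=\sum_b\Gamma_{Yb}c_b\phi_{k+1}+\zeta_Y\phi_k+\sum_b\Gamma'_{Yb}c_b^*\phi_{k-1}\,.\]
Consider the squared norms summed over $Y$. By Lemma~\ref{lem:coercive}, the first term gives at least $c\sum_b\|c_b\phi_{k+1}\|^2\geqslant c\|\phi_{k+1}\|^2$. The second gives at most $C\|\phi_k\|^2$, and the third at most $k\|\Gamma'\|_2^2\|\phi_{k-1}\|^2$. With Lemma~\ref{lem:linear},
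\[\|\phi_{k+1}\|\leqslant C_k\big(\|D\phi\|+N^{-1/6}+\|\phi_k\|+\|\phi_{k-1}\|\big)\,.\]
Since $\phi_0=0$, Markov's inequality and an induction yield
\[\frac12\leqslant\sum_{k\leqslant2C_0}\|\phi_k\|^2\leqslant C\big(\|D\phi\|^2+N^{-1/3}\big)\,.\]
Thus, for large $N$, $\|D\phi\|\geqslant c\|\phi\|$ on the hyperplane $\Omega_*^\perp$. By the min-max principle, the second eigenvalue of $D^*D$ is at least $c^2$. The first one is $0$, with eigenvector $\Omega$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:LSI}]
The gap follows from \eqref{eq:DE} and Proposition~\ref{prop:gap}. By Lemma~\ref{lem:ent} and Propositions~\ref{prop:apriori}, \ref{prop:number} and~\ref{prop:gap}, for all $\psi\in\V$,
\[\Ent_\rho(\psi)\leqslant C\av{\cN+1}_{\psi^\perp}\leqslant C\big(\|D\psi\|^2+\|\psi^\perp\|^2\big)\leqslant c_0^{-1}\mathcal E(\psi)\]
for some constant $c_0>0$. In particular $\alpha_N\geqslant c_0$.

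The entropy decay follows by a known interpolation argument \cite{TPK,GW,BRS}, which we recall. The norms $\|X\|_{p,\rho}=\|\rho^{1/2p}X\rho^{1/2p}\|_p$ form a complex interpolation scale. With $\psi=\rho^{1/4}X\rho^{1/4}$ and $p_t=2+4c_0t$, using $\mathcal E(\psi^*)=\mathcal E(\psi)$,
\[\partial_t\|e^{t\mathcal L}X\|_{p_t,\rho}^2\big|_{t=0}=c_0\big(\Ent_\rho(\psi)+\Ent_\rho(\psi^*)\big)-2\mathcal E(\psi)\leqslant0\,.\]
The differentiated quantity is $\mathcal C^1$ in $(t,X)$ for $X\neq0$. By compactness, at fixed $N$, $\|e^{t\mathcal L}\|_{2\to p_t}\leqslant1+o(t)$. Interpolating with $\|e^{t\mathcal L}\|_{1\to1}\leqslant1$, we get for $\vartheta\in(0,1)$
\[\|e^{t\mathcal L}\|_{p\to r}\leqslant(1+o(t))^\vartheta\,,\qquad1-\frac1p=\frac\vartheta2\,,\quad1-\frac1r=\vartheta\Big(1-\frac1{p_t}\Big)\,.\]
Take $X=\rho^{-1/2}\sigma_0\rho^{-1/2}$, so that $e^{t\mathcal L}X=\rho^{-1/2}\sigma_t\rho^{-1/2}$. As $(1-1/p)^{-1}\ln\|X\|_{p,\rho}\to S(\sigma_0|\rho)$ when $p\to1$, letting $\vartheta\to0$ gives
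\[(1+2c_0t)S(\sigma_t|\rho)\leqslant S(\sigma_0|\rho)+o(t)\,,\]
uniformly in $\sigma_0$. Iterating this proves the decay at rate $2c_0$. The last claim follows from Pinsker's inequality and $S(\sigma_0|\rho)\leqslant\ln\|\rho^{-1}\|\leqslant CN$.
\end{proof}

\section{Other proofs}\label{sec:other}

\subsection{The approximate P\L{} inequality}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Assume $\alpha_N\geqslant\alpha>0$ and let $m=\mu(\theta)$. We only use the results of Section~\ref{sec:prelim}, and constants depend on $d,\kappa$ only.

We may suppose that $|\theta|_\infty\leqslant C_1:=1+\sup_{m'\in\mathcal M}|h+Jm'|_\infty$. Indeed, at most $|\na F(m)|^2$ sites violate this bound. Setting $\theta_i=0$ at those sites changes $F$ by at most $C|\na F(m)|^2$, and multiplies $|\na F|$ by at most $C$.

Let $\theta(t)$ solve the Hartree equation
\[\partial_t\theta\cdot s=\ii[b\cdot s,\theta\cdot s]\,,\qquad b(t)=h+J\mu(\theta(t))\,,\qquad\theta(0)=\theta\,.\]
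It conjugates each site by a unitary, so it preserves the entropy and $|\theta(t)|_\infty\leqslant C$. It preserves $F$ too, since $b\cdot\partial_t\mu(\theta)=0$. Put $\varrho(t)=\theta(t)-b(t)=\na F(\mu(\theta(t)))$. Then $\partial_t\theta\cdot s=-\ii[\varrho\cdot s,\theta\cdot s]$, so $|\partial_t\theta|+|\partial_t\varrho|\leqslant C|\varrho|$. Moreover $|\varrho|_\infty\leqslant C$, so a gradient step of small constant size from $\mu(\theta(t))$ stays in a region where $\na^2F\leqslant C$. It thus decreases $F$ by at least $c|\varrho(t)|^2$. Therefore
\begin{equation}\label{eq:rho}
|\varrho(t)|^2\leqslant\min\big(e^{C|t|}|\na F(m)|^2,\ C(F(m)-\min F)\big)\,,
\end{equation}
and $|b(t+u)-\theta(t)|\leqslant Ce^{C|u|}|\varrho(t)|$.

We compare $\psi_t=e^{-\ii tH}\Omega_\theta e^{\ii tH}$ with $\Omega_{\theta(t)}$ by Pickl's counting method \cite{Pickl}. With $\bar s=s-\mu(\theta(t))$ and $Q=-\frac12\bar s\cdot J\bar s$, the operator $H+b(t)\cdot s-Q$ is a scalar. Hence
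\[\partial_t\av{\cN_{\theta(t)}}_{\psi_t}=\av{\ii[Q^+-Q^-,\cN_{\theta(t)}]}_{\psi_t}\,.\]
By Lemma~\ref{lem:product}, the form of $Q^\pm$ is bounded by $C(\cN_{\theta(t)}+1)$. Decompose $Q^\pm$ into its five components, which shift $\cN_{\theta(t)}$ by $-2,\dots,2$. They are the Fourier coefficients of $x\mapsto e^{\ii x\cN_{\theta(t)}}Q^\pm e^{-\ii x\cN_{\theta(t)}}$, so they obey the same bound, and so does the commutator. By Gr\"onwall's lemma, $\av{\cN_{\theta(t)}}_{\psi_t}\leqslant e^{C|t|}$. Using Lemma~\ref{lem:product} again,
\[\|(B^\pm(u)-\theta(t))\psi_t\|=\|(B^\pm-\theta(t))\psi_{t+u}\|\leqslant Ce^{C|u|}\big(e^{C|t|}+|\varrho(t)|\big)\,.\]
So \eqref{eq:freezeQ} gives $\mathcal Q(\psi_t)\leqslant C|\varrho(t)|^2+C\min(e^{C|t|},N)$.

Since $-\ln\Tr e^{-H}\leqslant\min F$, we have $F(m)-\min F\leqslant S(\rho_\theta|\rho)$. The LSI and \eqref{eq:dirichlet} then yield
\[\alpha(F(m)-\min F)\leqslant C\int g(t)|\varrho(t)|^2\dd t+o(N)\,,\]
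uniformly in $m$. Use the first bound of \eqref{eq:rho} for $|t|\leqslant T$ and the second one for $|t|>T$. If $T$ is large enough, depending on $\alpha$, the latter contribution is absorbed by the left-hand side.
\end{proof}

\subsection{Coarse-graining}\label{sec:coarse}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
At a critical point $m^*=\mu(\theta^*)$, we have $|\theta^*|_\infty\leqslant C$ and, for $m=\mu(\theta)$,
\[F(m)-F(m^*)=S(\rho_\theta|\rho_{\theta^*})-\frac12(m-m^*)\cdot J(m-m^*)\,.\]
The upper bound follows by using $S(\tau|\tau')\leqslant\Tr((\tau-\tau')^2\tau'^{-1})$ at each site. Under \eqref{eq:EB}, the minimiser of $F$ and any other critical point are equal to $m^*$. Given $m$, let $R=|m-m^*|$ and let $m'\in\mathcal M$ minimise $F+\frac{\lambda R}2|\cdot-m|$. Then $|\na F(m')|\leqslant\lambda R/2$, so $|m'-m^*|\leqslant R/2$ and $|m'-m|\geqslant R/2$. Hence $F(m)\geqslant F(m')+\lambda R^2/4$.
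\end{proof}

Proposition~\ref{prop:improve} relies on the following known fact.

\begin{theorem}[from \cite{RB,BN}, see also \cite{BCR}]\label{thm:unique}
Let $\Phi\in\mathcal C^2(\R^L)$ satisfy $\Phi-\min\Phi\leqslant A|\na\Phi|^2$, with a bounded set of minimisers. Then $\Phi$ has a unique minimiser, at which $\na^2\Phi$ is positive definite.
\end{theorem}

Briefly, by \cite{RB} the minimisers form a $\mathcal C^1$ manifold without boundary, whose tangent spaces are the kernels of $\na^2\Phi$. The gradient flow retracts $\R^L$ onto it. Being compact and contractible, it is a point.

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
It suffices to show that every subsequence has a further subsequence along which the conclusion holds. Fix $\varepsilon=\varepsilon(d)>0$ such that $(\na\mu)^{-1}\geqslant2\varepsilon$ everywhere, and use \eqref{eq:split}. We may assume that $L$ is constant. If $L=0$ then $F$ is $\varepsilon$-strongly convex and we are done.

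Otherwise, put $Vy=\sqrt N\sum_ky_kv_k$ for $y\in\R^L$, and let $P=VV^T/N$ be the projection on the range of $V$. With $K=q\kappa$, the matrix $G=J-KP$ satisfies $G\leqslant\varepsilon$ and has entries $\mathcal O(1/N)$. As in \cite{BBD,Mon}, consider the envelope
\[\Phi_N(y)=\frac1N\min_m\Big(F(m)-\min F+\frac K2|Pm-Vy|^2\Big)\,,\]
whose minimum is $0$. The function of $m$ has Hessian $(\na\mu)^{-1}-G\geqslant\varepsilon$. Its minimiser $m_y=\mu(\theta_y)$ is therefore smooth in $y$, and
\[\theta_y=h+Gm_y+KVy\,,\qquad\na\Phi_N(y)=K\Big(y-\frac{V^Tm_y}N\Big)\,,\qquad\na F(m_y)=V\na\Phi_N(y)\,.\]
In particular $|\na\Phi_N(y)-Ky|\leqslant C$ and $|\theta_y|_\infty\leqslant C(1+|y|)$. Following \cite{Mon}, these identities transfer \eqref{eq:aPL} to the envelope:
\begin{equation}\label{eq:PLPhi}
\Phi_N(y)=\frac{F(m_y)-\min F}N+\frac{|\na\Phi_N(y)|^2}{2K}\leqslant\Big(A+\frac1{2K}\Big)|\na\Phi_N(y)|^2+o(1)\,.
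\end{equation}

Let dots denote derivatives in $y$ along a unit direction. From $((\na\mu)^{-1}-G)\dot m=KV\dot y$ we get $|\dot m|\leqslant C\sqrt N$, and then $|\dot\theta|_\infty\leqslant C$. Next,
\[((\na\mu)^{-1}-G)\ddot m=(\na\mu)^{-1}\na^2\mu(\dot\theta,\dot\theta)\,,\]
so $|\ddot m|/\sqrt N$ is bounded locally in $y$, uniformly in $N$. Hence $(\Phi_N)$ is bounded in $\mathcal C^3_{loc}$, and a subsequence converges in $\mathcal C^2_{loc}$ to some $\Phi$. By \eqref{eq:PLPhi} and the bound $|\na\Phi(y)-Ky|\leqslant C$, Theorem~\ref{thm:unique} applies to $\Phi$.

Let $y_N$ minimise $\Phi_N$; it converges to the minimiser of $\Phi$. For some $c'>0$ and all large $N$,
\[\forall y\in\R^L,\qquad|\na\Phi_N(y)|\geqslant c'|y-y_N|\,.\]
Indeed, this holds near the minimiser of $\Phi$ by convergence of the Hessians, outside a large ball by the linear growth of $\na\Phi_N$, and in between because $\na\Phi$ does not vanish.

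Finally, let $m\in\mathcal M$ and $y=V^Tm/N$, so that $Pm=Vy$. The penalised function has gradient $\na F(m)$ at $m$, hence $|m-m_y|\leqslant|\na F(m)|/\varepsilon$. It follows that $\sqrt N|\na\Phi_N(y)|=K|P(m-m_y)|\leqslant C|\na F(m)|$, and
\[|m-m_{y_N}|\leqslant|m-m_y|+C\sqrt N|y-y_N|\leqslant C(1+1/c')|\na F(m)|\,.\]
This is \eqref{eq:EB} with $m^*=m_{y_N}$.
\end{proof}

\subsection{The permutation-invariant case}

\begin{proof}[Proof of Corollary~\ref{cor:homogeneous}]
With $\bar x=\frac1N\sum_im_i$, we have $\na_iF(m)=\theta_i-\mathsf h-\mathsf J\bar x+\mathsf Jm_i/N$.

Suppose that the LSI is uniform, so that \eqref{eq:EB} holds for large $N$. By uniqueness, $m^*=(x_N,\dots,x_N)$. Apply \eqref{eq:EB} at $m=(x,\dots,x)$ and let $N\to\infty$. We get $|\na\mathsf F(x)|\geqslant\lambda|x-x_*|$, where $x_*$ is a limit point of $(x_N)$. So the minimiser of $\mathsf F$ is $x_*$, it is the only critical point, and it is non-degenerate.

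Conversely, suppose that $x_*$ is the only critical point and is non-degenerate. Since $|\na\mathsf F|$ blows up at the boundary, $|\na\mathsf F(x)|\geqslant c|x-x_*|$ for all $x$ (constants now depend on $\mathsf h,\mathsf J$). Given $m$, let $x'=\mu(\mathsf h+\mathsf J\bar x)$, with $\mu$ acting on one site. As $\mu$ is Lipschitz, $\sum_i|m_i-x'|^2\leqslant C(|\na F(m)|^2+1)$. Since $\na\mathsf F(x')=\mathsf J(\bar x-x')$, we deduce
\[\sum_i|m_i-x_*|^2\leqslant C(|\na F(m)|^2+1)\,.\]
Using this also at a minimiser $m^*$ of $F$ gives $|m-m^*|^2\leqslant C(|\na F(m)|^2+1)$. The upper bound of Lemma~\ref{lem:growth} then yields \eqref{eq:aPL}. We conclude by Proposition~\ref{prop:improve} and Theorem~\ref{thm:LSI}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCL} K. Ball, E. Carlen, E. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. \emph{Invent. Math.} 115, 1994.
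\bibitem{BBLRS} J. Basso, T. Bergamaschi, L. Lin, M. Ragone, K. Stubbs. Spectral gap of the Davies generator for the mean-field Heisenberg model. arXiv:2607.21798.
\bibitem{BB} R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276, 2019.
\bibitem{BBD} R. Bauerschmidt, T. Bodineau, B. Dagallier. A criterion on the free energy for log-Sobolev inequalities in mean-field particle systems. arXiv preprint, 2025.
\bibitem{BRS} S. Becker, C. Rouz\'e, R. Salzmann. Hypercontractivity and entropy decay for infinite-dimensional quantum Gibbs samplers. arXiv:2610.06764.
\bibitem{BN} A. Ben Nejma. Polyak-\L ojasiewicz inequality is essentially no more general than strong convexity for $C^2$ functions. arXiv preprint, 2025.
\bibitem{Ber} T. Bergamaschi. Fast mixing of all-to-all quantum systems at high temperatures. arXiv:2606.26090.
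\bibitem{BC} T. Bergamaschi, C.-F. Chen. Fast mixing of quantum spin chains at all temperatures. arXiv:2510.08533.
\bibitem{BDP} N. Bertoni, G. De Palma. Rapid mixing for Gibbs samplers for quantum spin systems with all-to-all interactions. arXiv:2610.40361.
\bibitem{BCR} N. Boumal, C. Criscitiello, Q. Rebjock. Smooth, globally Polyak-\L ojasiewicz functions are nonlinear least-squares. arXiv:2604.07972.
\bibitem{CKG} C.-F. Chen, M. Kastoryano, A. Gily\'en. An efficient and exact noncommutative quantum Gibbs sampler. arXiv:2311.09207.
\bibitem{CR} C.-F. Chen, C. Rouz\'e. Quantum Gibbs states are locally Markovian. arXiv:2504.02208.
\bibitem{CDL1} H. Chen, Z. Ding, J. Lu. Size-independent logarithmic Sobolev inequalities for quantum Gibbs samplers. arXiv:2610.31571.
\bibitem{CDL2} H. Chen, Z. Ding, J. Lu. Mixing of quantum Gibbs samplers across the phase transition of the transverse-field Ising model. arXiv:2612.38475.
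\bibitem{DGPS} M. Delgadino, R. Gvalani, G. Pavliotis, S. Smith. Phase transitions, logarithmic Sobolev inequalities, and uniform-in-time propagation of chaos for weakly interacting diffusions. \emph{Comm. Math. Phys.} 401, 2023.
\bibitem{Eldan} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{ELRS} S. Escobar, L. Lin, M. Ragone, K. Stubbs. On the metastability of the mean-field interchange model for local dimension $\geq3$. arXiv:2610.01987.
\bibitem{GW} L. Gao, L. Wang. Quantum entropy contraction and factorization from hypercontractivity. arXiv:2609.20753.
\bibitem{Huang} X. Huang. Slow mixing of Gibbs sampling for the quantum Curie-Weiss model. arXiv:2611.34682.
\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty, J. P. Solovej. Bogoliubov spectrum of interacting Bose gases. \emph{Comm. Pure Appl. Math.} 68, 2015.
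\bibitem{Mon} P. Monmarch\'e. Equivalence between $N$-particle log-Sobolev inequalities and non-linear \L ojasiewicz inequalities for a class of mean field systems. arXiv preprint, September 2026.
\bibitem{OZ} R. Olkiewicz, B. Zegarli\'nski. Hypercontractivity in noncommutative $L_p$ spaces. \emph{J. Funct. Anal.} 161, 1999.
\bibitem{Pickl} P. Pickl. A simple derivation of mean field limits for quantum systems. \emph{Lett. Math. Phys.} 97, 2011.
\bibitem{RMCG} L. Raikovich, J. M\'ak, C. Czab\'an, A. Gily\'en. The complete phase diagram of detailed-balanced Gibbs samplers for the mean-field Heisenberg model. arXiv:2610.06818.
\bibitem{RB} Q. Rebjock, N. Boumal. Fast convergence to non-isolated minima: four equivalent conditions for $C^2$ functions. arXiv:2303.00096.
\bibitem{RX} \'E. Ricard, Q. Xu. A noncommutative martingale convexity inequality. \emph{Ann. Probab.} 44, 2016.
\bibitem{RFA} C. Rouz\'e, D. Stilck Fran\c ca, \'A. Alhambra. Efficient thermalization and universal quantum computing with quantum Gibbs samplers. arXiv:2403.12691.
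\bibitem{TPK} K. Temme, F. Pastawski, M. Kastoryano. Hypercontractivity of quasi-free quantum semigroups. \emph{J. Phys. A} 47, 2014.
\end{thebibliography}

\end{document}
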